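\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}

\begin{document}

\title{On the complexity of topological sliceness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that it is $\PSPACE$-hard to decide whether a knot in $S^3$, given by a triangulation or by a surgery diagram, is topologically slice. For knots given by planar diagrams the problem is $\coNP$-hard, so it is not in $\NP$ unless $\NP=\coNP$. Finally, we show that topological homology cobordism of triangulated closed $3$-manifolds is $\PSPACE$-hard, over $\Z$ and over $\Q$.
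\end{abstract}

\maketitle

\section{Introduction}

\subsection{Summary}
We turn a quantified Boolean formula, in polynomial time, into a knot in $S^3$ that is topologically slice if and only if the formula is false. When the formula is true, the knot is not slice in any rational homology ball. The knot is produced as a surgery diagram and as a subcomplex of a triangulation. If the formula has no universal quantifiers, we can produce a planar diagram instead.

The main tool is a reduction of certain word problems to sliceness. It relies on Freedman's theory to construct slice disks and on von Neumann $\rho$-invariants to obstruct them. We apply it to iterated Baumslag--Solitar groups, in which a short word can express that one very large integer divides another.

\subsection{Context}
A knot in $S^3$ is \emph{topologically slice} if it bounds a locally flat disk in $B^4$. Slice knots were introduced by Fox and Milnor~\cite{FM}. There is an infinite hierarchy of obstructions to topological sliceness~\cite{COT,CT,CHL}, and there are constructions of slice disks that have no smooth counterpart~\cite{FQ,FT,CFT}. However, no algorithm is known that decides whether a knot is slice; see for instance~\cite{DLM}.

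The three-dimensional versions of this problem are much better understood. Recognizing the unknot, and more generally bounding the Seifert genus of a knot in $S^3$, lies in $\NP\cap\coNP$~\cite{HLP,AHT,Lac}. On the side of lower bounds, several problems about links in $S^3$ are $\NP$-hard~\cite{LacHard,KT,dMRST}. The closest of these results to ours is due to de Mesmay, Rieck, Sedgwick and Tancer~\cite{dMRST}, who proved $\NP$-hardness of the smooth $4$-ball Euler characteristic of links, and of finding a smoothly slice sublink of a given size. Their reductions use links with an unbounded number of components. We are not aware of a published hardness result for sliceness of knots.

\begin{question}\label{q:slice}
How hard is it to decide whether a knot is topologically slice? In particular, do slice knots have certificates that can be checked in polynomial time, as unknots do?
\end{question}

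Theorems~\ref{thm:main} and~\ref{thm:diagram} give lower bounds, and they answer the second part negatively unless $\NP=\coNP$. The analogue of concordance for $3$-manifolds is homology cobordism, and we also address the following question.

\begin{question}\label{q:hc}
How hard is it to decide whether two triangulated closed $3$-manifolds are topologically homology cobordant?
\end{question}

\subsection{Lower bounds for sliceness}
The ways of presenting a knot to an algorithm are recalled in Section~\ref{sec:inputs}.

\begin{theorem}\label{thm:main}
It is $\PSPACE$-hard to decide whether a knot in the $1$-skeleton of a triangulation of $S^3$ is topologically slice. The same holds for knots in $S^3$ given by surgery diagrams.
\end{theorem}

In particular, this problem is both $\NP$-hard and $\coNP$-hard, and it lies outside the polynomial hierarchy unless that hierarchy equals $\PSPACE$.

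\begin{theorem}\label{thm:diagram}
It is $\coNP$-hard to decide whether a knot given by a planar diagram is topologically slice.
\end{theorem}

\begin{remark}\label{rem:rational}
All reductions are polynomial-time many-one reductions. Every knot that they produce is either topologically slice in $B^4$, or not topologically slice in any rational homology ball. Hence both theorems also hold for sliceness in integral or rational homology balls. They apply a fortiori to topological concordance and to the topological $4$-genus.
\end{remark}

For Question~\ref{q:hc} we obtain the following.

\begin{corollary}\label{cor:hc}
It is $\PSPACE$-hard to decide whether a triangulated closed oriented $3$-manifold is topologically homology cobordant to $S^1\times S^2$. This holds with integer coefficients and with rational coefficients.
\end{corollary}

\subsection{Word problems and slice knots}
We write $[a,b]=aba^{-1}b^{-1}$. A group is \emph{poly-torsion-free-abelian} (PTFA) if it has a finite normal series with torsion-free abelian quotients. Call an element of a group \emph{visible} if some homomorphism to a PTFA group does not kill it.

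\begin{definition}\label{def:pres}
A \textbf{commutator presentation} is a presentation
$$\cP=\langle x_0,\dots,x_n \mid x_i=[x_{p(i)},w_i],\ 1\le i\le n\rangle,$$
where $n\geq 1$, $0\le p(i)<i$, and each $w_i$ is an arbitrary word in $x_0^{\pm1},\dots,x_n^{\pm1}$. It presents a group $G_\cP$. Its \textbf{length} is $|\cP|=n+\sum_i|w_i|$. The \textbf{height} of a generator is given by $h(x_0)=0$ and $h(x_i)=h(x_{p(i)})+1$, and $h(\cP)$ is the largest height of a generator.
\end{definition}

The word $w_i$ may involve $x_i$. For example, the relation $x_1=[x_0,x_1]$ says that $x_0x_1x_0^{-1}=x_1^2$, and it defines the Baumslag--Solitar group $BS(1,2)$.

\begin{theorem}\label{thm:word}
Given a commutator presentation $\cP$, one can construct, in time polynomial in $|\cP|$, a surgery diagram of a knot $K\subset S^3$ with the following properties.
\begin{enumerate}
\item If $x_n=1$ in $G_\cP$, then $K$ is topologically slice.
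\item If $x_n$ is visible in $G_\cP$, then the $0$-surgery on $K$ bounds no compact oriented topological $4$-manifold with the rational homology of $S^1$.
\end{enumerate}
A planar diagram of a knot with the same two properties can be constructed in time polynomial in $|\cP|$ and $2^{h(\cP)}$.
\end{theorem}

\subsection{Remarks on the methods and their limits}
Part (1) of Theorem~\ref{thm:word} is an application of a theorem of Cochran, Friedl and Teichner~\cite{CFT}. Part (2) uses the obstructions of Cochran, Orr and Teichner~\cite{COT}. The idea of choosing a companion knot whose signatures exceed the Cheeger--Gromov bound is due to Cochran and Teichner~\cite{CT}, and Cha's linear estimate for that bound~\cite{Cha} keeps the companion of polynomial size. Our duality argument is a cohomological form of the higher-order Blanchfield duality used by Cochran, Harvey and Leidy~\cite{CHL}, whose iterated doubles are close relatives of our knots.

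The arithmetic starts from Plaisted's encoding of truth assignments by orders of roots of unity~\cite{Pla}. We iterate such an encoding, once for each universal quantifier. The resulting integers are towers of exponentials, in the spirit of the power circuits used to study Baumslag's one-relator group~\cite{MUW,DMW}.

We caution the reader about three points. The slice disks that we obtain are only locally flat, so we prove nothing about the complexity of smooth sliceness. Each universal quantifier doubles the number of strands in our planar diagrams, so we do not obtain $\PSPACE$-hardness for planar diagrams. Finally, we give no upper bound, and we do not settle whether sliceness is decidable.

\subsection{Outline}
Section~\ref{sec:background} collects the results that we quote. In Section~\ref{sec:hardness} we encode formulas by integers and integers by group elements, and we deduce Theorems~\ref{thm:main} and~\ref{thm:diagram} and Corollary~\ref{cor:hc} from Theorem~\ref{thm:word}. In Section~\ref{sec:criterion} we prove a sliceness criterion for certain satellite knots. In Section~\ref{sec:knots} we construct the knots and prove Theorem~\ref{thm:word}.

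\section{Background}\label{sec:background}

\subsection{Knots as inputs}\label{sec:inputs}
A \emph{surgery diagram} of a knot is a planar diagram of a link $L\cup K$, with integer framings on $L$ written in unary, such that surgery on $L$ gives $S^3$. It represents the image of $K$ in the surgered manifold. A planar diagram is the special case $L=\emptyset$. Our triangulations are simplicial.

A diagram of a framed link can be converted in polynomial time into a triangulation of the surgered manifold, with any unframed components in the $1$-skeleton. Indeed, one triangulates $S^3$ with the link as a subcomplex~\cite{HLP}, subdivides, drills out the framed components, and fills along edge loops of polynomial length. Thus it suffices to prove Theorem~\ref{thm:main} for surgery diagrams.

\subsection{Rational homology circles}
We write $M_K$ for the $0$-surgery on a knot $K$. A \emph{rational homology circle} is a compact oriented topological $4$-manifold $W$ with $H_*(W;\Q)\cong H_*(S^1;\Q)$. If $\partial W=M_K$, then $H_2(W,M_K;\Q)\cong H^2(W;\Q)=0$, so the meridian of $K$ generates $H_1(W;\Q)$. The exterior of a locally flat slice disk for $K$ in a rational homology ball is a rational homology circle with boundary $M_K$.

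For a group $G$, we write $G^{(k)}$ for the \emph{rational} derived series. That is, $G^{(0)}=G$, and $G^{(k+1)}$ is the kernel of $G^{(k)}\to H_1(G^{(k)};\Q)$. The quotients $G/G^{(k)}$ are PTFA, and every homomorphism from $G$ to a PTFA group kills some $G^{(k)}$. So an element is visible if and only if it lies outside $\bigcap_k G^{(k)}$.

If $\Gamma$ is PTFA, then $\cR=\Q\Gamma$ is an Ore domain, with a skew field of fractions $\cK$. For a space $Y$ with a homomorphism $\pi_1(Y)\to\Gamma$, let $C_*(Y;\cR)$ be the rational chain complex of the induced $\Gamma$-cover, regarded as a complex of free left $\cR$-modules. Twisted homology and cohomology are computed from this complex.

\begin{lemma}[{\cite[Section 2]{COT}}]\label{lem:acyclic}
Let $Y$ have the homotopy type of a finite complex, and let $\mu\colon S^1\to Y$ be a rational homology equivalence. If $\Gamma$ is PTFA and $\pi_1(Y)\to\Gamma$ does not kill $\mu$, then $\cK\otimes_\cR C_*(Y;\cR)$ is acyclic. Hence $H_*(Y;\cK)=0$ and $H^*(Y;\cK)=0$.
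\end{lemma}

\subsection{Von Neumann $\rho$-invariants}
Cheeger and Gromov~\cite{CG} associate a real number $\rho(M,\phi)$ to a closed oriented $3$-manifold $M$ and a homomorphism $\phi\colon\pi_1(M)\to\Gamma$. If $\phi$ extends over a compact oriented topological $4$-manifold with boundary $M$, then $\rho(M,\phi)$ is the difference between the $L^2$-signature and the ordinary signature of that $4$-manifold.

\begin{theorem}[{\cite[Theorem 4.2]{COT}}]\label{thm:vanish}
Suppose that $M_K$ bounds a rational homology circle $W$, that $\Gamma$ is PTFA, and that $\phi\colon\pi_1(M_K)\to\Gamma$ extends over $\pi_1(W)$. Then $\rho(M_K,\phi)=0$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.5]{Cha}}]\label{thm:cha}
If a closed oriented $3$-manifold $M$ has a triangulation with $\tau$ tetrahedra, then $|\rho(M,\phi)|\le 363090\,\tau$ for every homomorphism $\phi$ from $\pi_1(M)$ to any group.
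\end{theorem}

For a knot $J$, let $\rho_0(J)$ be the average of its Levine--Tristram signature function over the unit circle. If $J$ is the connected sum of $N$ copies of a fixed trefoil, then $|\rho_0(J)|=4N/3$.

\subsection{Infection}\label{sec:infection}
Let $R\subset S^3$ be a knot, and let $\eta=\eta_0\cup\dots\cup\eta_r$ be an unlink in $S^3$ disjoint from $R$. Replace a tubular neighborhood of each $\eta_i$ by a copy $E_i$ of the exterior of a knot $J$, matching the meridian of $J$ with the longitude of $\eta_i$, and the longitude of $J$ with the meridian of $\eta_i$. The result is again $S^3$, and the image of $R$ is the \emph{infected knot} $K=R(\eta;J)$. Equivalently, the strands of $R$ that pass through a disk bounded by $\eta_i$ are tied into $J$, with framing zero.

Collapsing each $E_i$ to a solid torus gives a degree one map $f\colon M_K\to M_R$. By van Kampen's theorem, $f$ is onto on fundamental groups, and its kernel is normally generated by the commutator subgroups of the groups $\pi_1(E_i)$.

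\begin{lemma}[{\cite[Lemma 2.3]{CHL}}]\label{lem:additivity}
Let $\Gamma$ be PTFA, and suppose that $\phi\colon\pi_1(M_K)\to\Gamma$ has abelian image on each $\pi_1(E_i)$, so that $\phi=\bar\phi\circ f_*$. Then
$$\rho(M_K,\phi)=\rho(M_R,\bar\phi)+\#\{i:\bar\phi(\eta_i)\neq1\}\cdot\rho_0(J).$$
\end{lemma}

\begin{theorem}[{\cite[Theorem 1.5]{CFT}}]\label{thm:cft}
Let $D\subset B^4$ be a slice disk for $R$. If every $\eta_i$ is null-homotopic in $B^4\setminus D$, then $R(\eta;J)$ is topologically slice for every knot $J$.
\end{theorem}

\begin{remark}
The theorem in~\cite{CFT} allows infection by any string link whose Milnor invariants vanish up to length $2c$, where $c$ is the number of double points of the null-homotopies. Theorem~\ref{thm:cft} is the case of the split string link with $J$ tied into each strand, all of whose Milnor invariants vanish. The multi-disk required there is obtained by joining disjoint disks bounded by the $\eta_i$ with thin bands that miss $R$.
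\end{remark}

\section{Hardness of sliceness}\label{sec:hardness}

We first deduce the lower bounds from Theorem~\ref{thm:word} and two propositions. The propositions are proved in Subsections~\ref{sec:arith} and~\ref{sec:group}.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:diagram} and Corollary~\ref{cor:hc}]
Consider a formula
$$\Phi=Q_1y_1\cdots Q_my_m\ \varphi(y_1,\dots,y_m),$$
where $m\ge1$, each $Q_i$ is $\exists$ or $\forall$, and $\varphi$ is in conjunctive normal form. Let $u$ be the number of universal quantifiers. Deciding whether $\Phi$ is false is $\PSPACE$-complete, and it is $\coNP$-complete when $u=0$~\cite{SM,Cook}.

Propositions~\ref{prop:arith} and~\ref{prop:group} give, in polynomial time, a commutator presentation $\cP$ of height $u+5$ whose last generator is trivial if $\Phi$ is false and visible if $\Phi$ is true. The knot $K$ of Theorem~\ref{thm:word} is then topologically slice if and only if $\Phi$ is false. This proves Theorem~\ref{thm:main}. When $u=0$ the height is $5$, so the planar diagram in Theorem~\ref{thm:word} is constructed in polynomial time. This proves Theorem~\ref{thm:diagram}. Remark~\ref{rem:rational} follows from Theorem~\ref{thm:word}(2).

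If $K$ is topologically slice, then removing a neighborhood of a pushed-in meridian from the disk exterior gives an integral homology cobordism from $M_K$ to $S^1\times S^2$. Conversely, a rational homology cobordism from $M_K$ to $S^1\times S^2$ can be capped with $S^1\times B^3$ to give a rational homology circle. Since $M_K$ can be triangulated in polynomial time, the corollary follows.
\end{proof}

\subsection{From formulas to divisibility}\label{sec:arith}

\begin{definition}
A \textbf{tower} with $\ell$ levels is a description of $\ell$ finite lists of positive integers. The entries of level $1$ are written in binary. Each entry of level $j+1$ is described by a finite sequence of pointers to entries $a_1,\dots,a_s$ of level $j$, with repetitions allowed, and it is equal to $\prod_{i=1}^s(2^{a_i}-1)$. The size of the tower is the length of this description.
\end{definition}

\begin{proposition}\label{prop:arith}
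From $\Phi$ one can compute, in polynomial time, a tower with $u+3$ levels and two entries $A,B$ of its last level, such that $A$ divides $B$ if and only if $\Phi$ is false.
\end{proposition}

The proof stores a set of truth assignments in the prime factors of the entries of one level. We write $v_p$ for the $p$-adic valuation, and we use three facts. First, if $e$ is the order of $2$ modulo an odd prime $p$, then $e>1$, and $p$ divides $2^a-1$ if and only if $e$ divides $a$. Second, if $e\mid a$, then $(2^a-1)/(2^e-1)\equiv a/e \pmod p$. Therefore
\begin{equation}\label{eq:val}
v_p(2^a-1)=v_p(2^e-1)\qquad\text{if } e\mid a \text{ and } p\nmid a.
\end{equation}
Third, by the theorem of Bang and Zsigmondy~\cite{Zs}, every integer $e>1$ other than $6$ is the order of $2$ modulo some prime.

\begin{definition}
A \textbf{code} on a finite set $V$ of symbols consists of positive integers $(a_v)_{v\in V}$ and a nonempty list of positive integers $g_1,\dots,g_q$, called \textbf{guards}. Put
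$$g=\gcd(g_1,\dots,g_q),\qquad Z(d)=\{v\in V: d\nmid a_v\},\qquad \cF=\{Z(p): p\text{ prime},\ p\mid g\}.$$
We call $\cF$ the \textbf{family} of the code. Let $P$ be the product of all the $a_v$ and all the guards. The code is \textbf{good} if
\begin{enumerate}
\item[(G1)] $P$ is odd and coprime to $2^P-1$, and
\item[(G2)] for every divisor $d$ of $g$, the set $Z(d)$ is the union of the $Z(p)$ over the primes $p\mid d$.
\end{enumerate}
\end{definition}

Deleting some symbols from a good code leaves a good code. The next lemma describes how we pass from one level to the next.

\begin{lemma}\label{lem:step}
Fix a good code on $V$ with family $\cF$. Choose a collection of subsets $S\subset V$, called forbidden, a finite set $V'$, and a subset $I_w\subset V$ for each $w\in V'$. Define a code on $V'$ by
$$a'_w=\prod_{v\in I_w}(2^{a_v}-1),$$
whose guards are the numbers $2^{g_i}-1$, together with $\prod_{v\in S}(2^{a_v}-1)$ for each forbidden set $S$. Then the new code is good. Its family consists of the sets
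$$\{w\in V': I_w\subset Z\},$$
where $Z$ ranges over those unions of nonempty subfamilies of $\cF$ that contain no forbidden set.
\end{lemma}

\begin{proof}
Write $g'$, $Z'$ and $P'$ for the objects associated with the new code. Its entries are odd. Let $p$ be an odd prime, and let $e$ be the order of $2$ modulo $p$. For $I\subset V$, the prime $p$ fails to divide $\prod_{v\in I}(2^{a_v}-1)$ exactly when $I\subset Z(e)$. Thus $Z'(p)=\{w:I_w\subset Z(e)\}$. Moreover, $p$ divides $g'$ if and only if $e\mid g$ and $Z(e)$ contains no forbidden set. Every divisor $e>1$ of $g$ is odd, so it is the order of $2$ modulo some prime. By (G2), the sets $Z(e)$ for these divisors are exactly the unions of nonempty subfamilies of $\cF$. This determines the new family.

Next we check (G1). Every prime factor of $P'$ divides $2^P-1$. Suppose that $p$ divides both $P'$ and $2^{P'}-1$. Then $e$ divides both $P$ and $P'$. A prime factor of $e$ therefore divides both $P$ and $2^P-1$, which contradicts (G1) for the old code.

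For (G2), it suffices to show that $v_p(g')\le v_p(a'_w)$ whenever $p$ divides both $g'$ and $a'_w$. In this case $e\mid g$, so $p$ divides $2^P-1$, and hence $p\nmid g$. Now $g'$ divides $\gcd_i(2^{g_i}-1)=2^g-1$, so \eqref{eq:val} gives $v_p(g')\le v_p(2^e-1)$. Since $p\mid a'_w$, we have $e\mid a_v$ for some $v\in I_w$. Thus $2^e-1$ divides $a'_w$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:arith}]
For $0\le k\le m$, let $T_k\subset\{0,1\}^k$ be the set of assignments to $y_1,\dots,y_k$ that make $Q_{k+1}y_{k+1}\cdots Q_my_m\,\varphi$ true. So $T_m$ is the set of satisfying assignments of $\varphi$, and $\Phi$ is true if and only if $T_0\ne\emptyset$. For $\alpha\in\{0,1\}^k$, put
$$V_k=\{\star\}\cup\{(i,b):1\le i\le k,\ b\in\{0,1\}\},\qquad Z_\alpha=\{\star\}\cup\{(i,\alpha_i):1\le i\le k\}.$$
We say that a good code on $V_k$ \emph{represents} $T_k$ if the nonempty members of its family are exactly the sets $Z_\alpha$ with $\alpha\in T_k$.

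\smallskip
\emph{Level $1$.} Choose $2m$ distinct primes $p_{i,b}$ in an interval $(x,2x)$ with $x\geq 2$. By the prime number theorem we may take $x$ polynomial in $m$. Take the single guard $g=\prod p_{i,b}$, and the symbols $(i,b)$ and $i$ for $1\le i\le m$, with
$$a_{(i,b)}=g/p_{i,b},\qquad a_i=g/(p_{i,0}\,p_{i,1}).$$
The family of this code consists of the sets $\{(i,b),i\}$. Condition (G2) holds because $g$ is squarefree. For (G1), suppose that one of the chosen primes $p$ divides $2^P-1$. The order of $2$ modulo $p$ divides both $P$ and $p-1$, so some chosen prime divides $p-1$. This is impossible, since the chosen primes are odd and exceed $(p-1)/2$.

\smallskip
\emph{Level $2$.} Apply Lemma~\ref{lem:step} with $V'=V_m$. Forbid the pairs $\{(i,0),(i,1)\}$. For each clause of $\varphi$, also forbid the set of all $(i,b)$ such that setting $y_i=b$ falsifies a literal of the clause. Put
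$$I_\star=\{1,\dots,m\},\qquad I_{(i,b)}=I_\star\cup\{(i,b)\}.$$
A union $Z$ that contains no forbidden pair records a partial assignment. If that assignment is not total, then $Z$ contains no $I_w$, and it can contribute only the empty set to the new family. If it is a total assignment $\alpha$, then $Z$ contains no forbidden set exactly when $\alpha$ satisfies $\varphi$, and in that case it contributes $Z_\alpha$. So the new code represents $T_m$.

\smallskip
\emph{Eliminating the quantifiers.} Suppose that we have a code representing $T_k$, with $k\geq1$. If $Q_k=\exists$, delete the symbols $(k,0)$ and $(k,1)$. The result represents $T_{k-1}$, and no new level is needed.

If $Q_k=\forall$, apply Lemma~\ref{lem:step} with $V'=V_{k-1}$. Forbid the pairs $\{(i,0),(i,1)\}$ for $i<k$, and put
$$I_w=\{w,(k,0),(k,1)\}\qquad\text{for } w\in V_{k-1}.$$
A nonempty union with no forbidden pair is a union of sets $Z_\alpha$, where the $\alpha\in T_k$ all have the same first $k-1$ coordinates $\beta$. It contributes $Z_\beta$ if both $(\beta,0)$ and $(\beta,1)$ occur among them, and it contributes the empty set otherwise. So the new code represents $T_{k-1}$.

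\smallskip
\emph{The last level.} We arrive at a good code at level $u+2$ that represents $T_0$. It has guards $g_1,\dots,g_q$ and one further entry $a=a_\star$. If $\Phi$ is true, then some prime factor of $g$ does not divide $a$. If $\Phi$ is false, then $Z(g)=\emptyset$ by (G2), so $g\mid a$. Add the entry $c=g_1\cdots g_q$ to this level, by concatenating the descriptions of the guards. At level $u+3$, put
$$A=\prod_{i=1}^q(2^{g_i}-1),\qquad B=(2^c-1)^{q-1}(2^a-1).$$

Suppose that $g\mid a$. Every root $\zeta$ of $\prod_i(t^{g_i}-1)$ is a root of $t^c-1$, and has multiplicity at most $q$. If its multiplicity is $q$, then $\zeta^g=1$, and so $\zeta^a=1$. Thus the monic polynomial $\prod_i(t^{g_i}-1)$ divides $(t^c-1)^{q-1}(t^a-1)$ in $\Z[t]$. Setting $t=2$ gives $A\mid B$.

Suppose instead that a prime $e$ divides $g$ but not $a$. Let $p$ be a prime factor of $2^e-1$, so that $2$ has order $e$ modulo $p$, and let $\nu=v_p(2^e-1)>0$. By (G1) we have $p\nmid c$. Hence \eqref{eq:val} gives $v_p(B)=(q-1)\nu$, whereas $v_p(A)\ge q\nu$. So $A\nmid B$.

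Finally, each level has $O(m)$ symbols, and it has $O(m^2)$ guards besides one for each clause. The entries of level $1$ have polynomially many digits, and every other entry is described by polynomially many pointers. So the tower is computed in polynomial time.
\end{proof}

\subsection{From divisibility to word problems}\label{sec:group}

\begin{proposition}\label{prop:group}
Given a tower with $\ell$ levels and two entries $A,B$ of its last level, one can compute in polynomial time a commutator presentation of height $\ell+2$ whose last generator is trivial if $A\mid B$, and visible if $A\nmid B$.
\end{proposition}

\begin{proof}
Begin with generators $c_0=x_0,c_1,\dots,c_\ell$ and relations $c_j=[c_{j-1},c_j]$. These say that $c_{j-1}c_jc_{j-1}^{-1}=c_j^2$, and they imply that
\begin{equation}\label{eq:comm}
[c_{j-1}^a,c_j^b]=c_j^{\,b(2^a-1)}\qquad\text{for all } a,b\ge1.
\end{equation}
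For every entry $a$ of level $j$, we produce a generator $z_a$ of height $j$ that is equal to $c_j^a$.

If $z$ is a generator equal to $c_1^b$ and $\varepsilon\in\{0,1\}$, then a new generator $z'$ with the relation $z'=[c_0,z^2c_1^\varepsilon]$ is equal to $c_1^{2b+\varepsilon}$. Starting from $c_1$ and reading binary digits, we obtain $z_a$ for the entries of level $1$. If $z$ is a generator equal to $c_{j+1}^b$ and $a$ is an entry of level $j$, then a new generator with the relation $z'=[z_a,z]$ is equal to $c_{j+1}^{b(2^a-1)}$, by \eqref{eq:comm}. Starting from $c_{j+1}$ and using one new generator for each pointer, we obtain the entries of level $j+1$.

Finally, add generators $d$ and $x_n$, with the relations
$$d=[z_A,d],\qquad x_n=[d,z_Bdz_B^{-1}].$$
We have a commutator presentation of height $\ell+2$ and of polynomial length. Eliminating the generators that merely name words gives
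$$G_\cP=\langle c_0,\dots,c_\ell,d\mid c_{j-1}c_jc_{j-1}^{-1}=c_j^2\ (1\le j\le\ell),\ \ c_\ell^Adc_\ell^{-A}=d^2\rangle,\qquad x_n=[d,c_\ell^Bdc_\ell^{-B}].$$
If $A\mid B$, then $c_\ell^Bdc_\ell^{-B}=d^{2^{B/A}}$, and so $x_n=1$.

Suppose that $A\nmid B$. For a group $\Gamma$ and an element $\gamma$ of infinite order, let
$$U(\Gamma,\gamma)=\Q\Gamma\otimes_{\Q\langle\gamma\rangle}\Q,$$
where $\gamma$ acts on $\Q$ as multiplication by $2$. This is a direct sum of lines indexed by $\Gamma/\langle\gamma\rangle$. The vector $e=1\otimes1$ satisfies $\gamma e=2e$, and the vectors $e$ and $\delta e$ are linearly independent whenever $\delta\notin\langle\gamma\rangle$. Put $\Gamma_0=\langle c_0\rangle\cong\Z$. Inductively, put $\Gamma_j=U(\Gamma_{j-1},c_{j-1})\rtimes\Gamma_{j-1}$, and let $c_j\in\Gamma_j$ be the vector $e$. Then $\Gamma_\ell$ is PTFA, each $c_j$ has infinite order in it, and the relations among the $c_j$ hold.

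Now let $U=U(\Gamma_\ell,c_\ell^A)$. Make $\widehat U=U\times\Lambda^2U$ into a group by
$$(v,\omega)(v',\omega')=(v+v',\ \omega+\omega'+v\wedge v').$$
The group $\Gamma_\ell$ acts on $\widehat U$ by automorphisms, and $\widehat U\rtimes\Gamma_\ell$ is PTFA. Since $(e,0)^2=(2e,0)$, sending $d$ to $(e,0)$ defines a homomorphism $G_\cP\to\widehat U\rtimes\Gamma_\ell$. It sends $c_\ell^Bdc_\ell^{-B}$ to $(e',0)$, where $e'=c_\ell^Be$. Since $c_\ell^B\notin\langle c_\ell^A\rangle$, we have $e\wedge e'\ne0$, so $(e,0)$ and $(e',0)$ do not commute. Thus $x_n$ is visible.
\end{proof}

\section{A sliceness criterion}\label{sec:criterion}

In this section we show that infection can be used to test an element of the group of a slice disk. The infection curves force every slice disk of the new knot to satisfy the relations of the given disk, in all PTFA quotients. Duality then shows that no further relation can hold in all of these quotients.

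\begin{definition}\label{def:marked}
A \textbf{marked disk} consists of a knot $R$, a smooth slice disk for $R$ in $B^4$ with exterior $X$, and an unlink $\eta=\eta_0\cup\dots\cup\eta_r$ in $S^3$ disjoint from $R$, such that:
\begin{enumerate}
\item $X$ is homotopy equivalent to a finite $2$-complex;
\item $\pi_1(M_R)\to\pi_1(X)$ is onto, and its kernel is the normal closure of $\eta_1,\dots,\eta_r$.
\end{enumerate}
The \textbf{marked element} is the class of $\eta_0$ in $\pi_1(X)$, which is defined up to conjugacy.
\end{definition}

\begin{proposition}\label{prop:criterion}
Let $(R,X,\eta)$ be a marked disk, and suppose that $M_R$ has a triangulation with $\tau$ tetrahedra. Let $J$ be the connected sum of $N=363090\,\tau$ copies of a trefoil, and let $K=R(\eta;J)$.
\begin{enumerate}
\item If the marked element is trivial, then $K$ is topologically slice.
\item If the marked element is visible, then $M_K$ bounds no rational homology circle.
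\end{enumerate}
\end{proposition}

We begin with the duality statement. Suppose that $M_K$ bounds a rational homology circle $W$. Let $\iota\colon M_K\to W$ be the inclusion, and let $j\colon M_K\to X$ be the composition of the degree one map $f\colon M_K\to M_R$ with the inclusion of $M_R=\partial X$.

\begin{lemma}\label{lem:duality}
Let $\Gamma$ be PTFA. Suppose that homomorphisms $\pi_1(W)\to\Gamma$ and $\pi_1(X)\to\Gamma$ agree on $\pi_1(M_K)$ and do not kill the meridian. Let $P_W$ and $P_X$ be the kernels of the maps from $H_1(M_K;\cR)$ to $H_1(W;\cR)$ and to $H_1(X;\cR)$, respectively. If $P_X\subset P_W$, then $P_X=P_W$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:images}
j^*H^2(X;\cR)\subset\iota^*H^2(W;\cR).
\end{equation}
Let $\xi\in H^2(X;\cR)$, and let $b\in H_1(M_K;\cR)$ be the Poincar\'e dual of $j^*\xi$. Since $f$ has degree one, $f_*b$ is dual to the restriction of $\xi$ to $M_R$. So $f_*b$ is, up to sign, the boundary of the class in $H_2(X,M_R;\cR)$ dual to $\xi$, and it vanishes in $H_1(X;\cR)$. Thus $b\in P_X\subset P_W$, and $b$ is the boundary of a class in $H_2(W,M_K;\cR)$. The dual of that class lies in $H^2(W;\cR)$ and restricts to $\pm j^*\xi$. This proves \eqref{eq:images}.

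By Lemma~\ref{lem:acyclic}, the spaces $X$ and $W$ are acyclic over $\cK$. By duality so is the pair $(W,M_K)$, and hence so is $M_K$. The Bockstein map $H^1(\,\cdot\,;\cK/\cR)\to H^2(\,\cdot\,;\cR)$ is therefore an isomorphism for all three spaces. It is natural, so \eqref{eq:images} gives
$$j^*H^1(X;\cK/\cR)\subset\iota^*H^1(W;\cK/\cR).$$
Now let $v\in P_W$. It follows that every class in $H^1(X;\cK/\cR)$ evaluates to zero on $j_*v$.

It remains to deduce that $j_*v=0$. Replace $X$ by a finite $2$-complex, with cellular chain complex $C_2\to C_1\to C_0$ over $\cR$, and represent $j_*v$ by a cycle $z\in C_1$. The complex $\cK\otimes C_*$ is exact. So $\partial\colon\cK\otimes C_2\to\cK\otimes C_1$ has a $\cK$-linear left inverse $s$, and $z=\partial s(z)$. Choose an $\cR$-basis of $C_2$. Each coordinate of $s$, restricted to $C_1$ and reduced modulo $\cR$, is a homomorphism $C_1\to\cK/\cR$. It vanishes on $\partial C_2$, so it is a cocycle, and hence it vanishes on $z$. Thus $s(z)\in C_2$, and $z$ is a boundary.
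\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
If the marked element is trivial, then every $\eta_i$ is null-homotopic in $X$. So (1) follows from Theorem~\ref{thm:cft}.

For (2), suppose that $M_K$ bounds a rational homology circle $W$. Put $H=\pi_1(X)$, $G=\pi_1(W)$ and $\Gamma_k=G/G^{(k)}$, and let $\phi_k\colon\pi_1(M_K)\to\Gamma_k$ be the induced map. We show that the marked element lies in $H^{(k)}$ for every $k$, so that it is not visible.

\smallskip
\emph{Step 1: $\phi_k$ is trivial on $\pi_1(E_i)$, for all $k$ and all $0\le i\le r$.}
This is clear for $k=0$. If it holds for $k$, then $\phi_{k+1}$ maps each $\pi_1(E_i)$ into the abelian group $G^{(k)}/G^{(k+1)}$. Write $\phi_{k+1}=\bar\phi\circ f_*$. Theorem~\ref{thm:vanish} and Lemma~\ref{lem:additivity} give
$$0=\rho(M_R,\bar\phi)+\#\{i:\bar\phi(\eta_i)\ne1\}\cdot\rho_0(J).$$
By Theorem~\ref{thm:cha}, we have $|\rho(M_R,\bar\phi)|\le N<|\rho_0(J)|$. Hence $\bar\phi(\eta_i)=1$ for every $i$. Since $\bar\phi(\eta_i)$ generates the image of $\pi_1(E_i)$, the claim holds for $k+1$.

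The map $j_\#\colon\pi_1(M_K)\to H$ is onto. By Section~\ref{sec:infection} and Definition~\ref{def:marked}(2), its kernel lies in the normal closure of the groups $\pi_1(E_i)$. So for every $k$ there is a homomorphism
$$\psi_k\colon H\to\Gamma_k\qquad\text{with}\qquad \phi_k=\psi_k\circ j_\#\quad\text{and}\quad\psi_k(\eta_0)=1.$$

\smallskip
\emph{Step 2: $\ker\psi_k=H^{(k)}$ for all $k\ge1$.}
The inclusion $H^{(k)}\subset\ker\psi_k$ holds because $\Gamma_k^{(k)}$ is trivial. For $k=1$ we have equality, because the meridian generates $H/H^{(1)}\cong\Z$ and has infinite order in $H_1(W;\Z)$. Assume equality for some $k\geq 1$, and take coefficients in $\cR=\Q\Gamma_k$. The maps $\phi_k$ and $\psi_k$ have the same image $\Gamma'$, and
$$H_1(M_K;\cR)=\bigoplus_{\Gamma_k/\Gamma'}H_1(\ker\phi_k;\Q),\quad H_1(X;\cR)=\bigoplus_{\Gamma_k/\Gamma'}H_1(H^{(k)};\Q),\quad H_1(W;\cR)=H_1(G^{(k)};\Q).$$
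The map from the first group to the second is induced, on each summand, by the surjection $\ker\phi_k\to H^{(k)}$, whose kernel is $\ker j_\#$. So $P_X$ is spanned by the translates of the classes of elements of $\ker j_\#$. Such an element is killed by $\phi_{k+1}$, so its class vanishes in $H_1(G^{(k)};\Q)$. Hence $P_X\subset P_W$, and Lemma~\ref{lem:duality} gives $P_X=P_W$.

Now let $x\in\ker\psi_{k+1}$, and choose $\gamma\in\pi_1(M_K)$ with $j_\#\gamma=x$. Then $\gamma\in\ker\phi_{k+1}\subset\ker\phi_k$, and the class of $\gamma$ in $H_1(M_K;\cR)$ lies in $P_W$. It therefore lies in $P_X$. This says that $x\in H^{(k)}$ vanishes in $H_1(H^{(k)};\Q)$, that is, $x\in H^{(k+1)}$. This completes the induction.

\smallskip
Since $\psi_k(\eta_0)=1$, the marked element lies in $H^{(k)}$ for every $k$.
\end{proof}

\section{Construction of the knots}\label{sec:knots}

In this section we prove Theorem~\ref{thm:word}. Fix a commutator presentation $\cP$. We construct two marked disks with group $G_\cP$ and marked element $x_n$. The first has a small Kirby diagram, and the second has an explicit planar diagram. See~\cite{GS} for Kirby calculus, and in particular~\cite[Section 6.2]{GS} for exteriors of ribbon disks.

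\subsection{Surgery diagrams}\label{sec:kirby}
Let $C_0,\dots,C_n$ be an oriented unlink, bounding disjoint disks $\Delta_0,\dots,\Delta_n$. A curve in its complement spells a word in $x_0,\dots,x_n$, by recording its signed intersections with the disks.

For $1\le i\le n$ we construct a curve $L_i$. Begin with a small meridian $m_i$ of $C_i$. Choose two further small meridians of $C_{p(i)}$, which we call \emph{tips}, and band each of them to $m_i$ along a thin band. Route and twist the two bands so that the resulting curve $L_i$ spells
$$x_i^{-1}\cdot x_{p(i)}\cdot w_i\,x_{p(i)}^{-1}\,w_i^{-1}.$$
We take the $3n$ small meridians to bound disjoint meridian disks. We take the $2n$ bands to be disjoint from each other, from the $C_k$, and from the meridian disks except at their own ends. The bands meet the disks $\Delta_k$ in arcs running across the bands. They may be tangled with each other in any way. Let $\eta_1,\dots,\eta_{2n}$ be small round circles, one around each band, and let $\eta_0$ be one more small meridian of $C_n$. The whole link can be drawn with $O(|\cP|)$ straight segments, and so with $O(|\cP|^2)$ crossings.

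Let $Y$ be the $4$-manifold whose Kirby diagram has dotted circles $C_1,\dots,C_n$ and $0$-framed $2$-handles along $L_1,\dots,L_n$. The curve $C_0$ is a knot $R\subset\partial Y$, and it bounds the disk obtained by pushing $\Delta_0$ into the $0$-handle. The exterior $X$ of this disk is described by putting a dot on $C_0$ as well.

\begin{proposition}\label{prop:kirby}
The manifold $Y$ is diffeomorphic to $B^4$, and $(R,X,\eta)$ is a marked disk with group $G_\cP$ and marked element $x_n$. The $0$-framings of the $\eta_i$ in the Kirby diagram are their $0$-framings in $\partial Y=S^3$.
\end{proposition}

\begin{proof}
Ignore $C_0$. We cancel the pairs $(C_i,L_i)$ in the order $i=1,\dots,n$, keeping track of $\eta$. At step $i$ the circle $C_{p(i)}$ is no longer in the diagram, so the two tips of $L_i$ bound disks that miss all other curves. Retract both tips along their bands, by an isotopy that moves no other curve. Then $L_i$ becomes the $0$-framed meridian $m_i$, whose meridian disk meets only $C_i$. Sliding a strand over $m_i$ just passes it through $C_i$. So cancelling this pair of handles erases $C_i$ and $m_i$, and leaves the other curves and their framings unchanged. After $n$ steps, only the small round circles $\eta_i$ remain. Thus $Y\cong B^4$, and $\eta$ is an unlink with the stated framings.

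The manifold $X$ has only handles of index at most $2$, and they give the presentation $\cP$ of $\pi_1(X)$. The curve $\eta_0$ represents $x_n$. Turned upside down, $X$ is obtained from $M_R\times[0,1]$ by attaching $2$-handles along meridians $\mu_1,\dots,\mu_n$ of $L_1,\dots,L_n$, followed by $3$-handles and a $4$-handle. So $\pi_1(M_R)\to\pi_1(X)$ is onto, and its kernel is the normal closure of the $\mu_i$. Each of $\eta_1,\dots,\eta_{2n}$ bounds a disk that meets the link of the Kirby diagram only in two points of some $L_i$, so it lies in this kernel.

Conversely, let $\mathcal N\subset\pi_1(M_R)$ be the normal closure of $\eta_1,\dots,\eta_{2n}$. We show that $\mu_i\in\mathcal N$ by descending induction on $i$. The disk $\Delta_i$ meets $L_1\cup\dots\cup L_n$ in the following points:
\begin{enumerate}
\item one point of $m_i$;
\item one point of each tip on $C_i$;
\item the two endpoints of each arc in which a band crosses $\Delta_i$.
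\end{enumerate}
A point of the second kind lies on a curve $L_k$ with $p(k)=i$. Then $k>i$, so a loop around this point lies in $\mathcal N$ by induction. A loop in $\Delta_i$ around an arc of the third kind can be slid along its band to one of the curves $\eta_k$, so it also lies in $\mathcal N$. The boundary of $\Delta_i$ is a longitude of $C_i$. It is trivial in $\pi_1(M_R)$, because $M_R$ is the $0$-surgery on all the $C_k$ and $L_k$. Hence the loop around the remaining point lies in $\mathcal N$, and this loop is conjugate to $\mu_i^{\pm1}$.
\end{proof}

\subsection{Planar diagrams}

\begin{proposition}\label{prop:ribbon}
In time polynomial in $|\cP|$ and $2^{h(\cP)}$, one can construct a planar diagram of $R\cup\eta$ for a marked disk with group $G_\cP$ and marked element $x_n$. In this diagram, the $\eta_i$ are disjoint round circles, each enclosing at most $2^{h(\cP)}$ parallel strands of $R$.
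\end{proposition}

\begin{proof}
We first rewrite $\cP$ as a Wirtinger presentation. Put $s_i=2^{h(x_i)}$. We introduce generators $t_{i,k}$ and signs $\varepsilon_{i,k}$ for $1\le k\le s_i$, starting with $t_{0,1}=x_0$ and $\varepsilon_{0,1}=1$. For $i\ge1$, write $j=p(i)$, so that $s_i=2s_j$. For $1\le k\le s_j$, define
\begin{equation}\label{eq:wirt}
t_{i,k}=t_{j,k},\qquad t_{i,s_i+1-k}=w_i\,t_{j,k}\,w_i^{-1},
\end{equation}
and put $\varepsilon_{i,k}=\varepsilon_{j,k}=-\varepsilon_{i,s_i+1-k}$. Let $\hat x_i$ be the word $t_{i,1}^{\varepsilon_{i,1}}\cdots t_{i,s_i}^{\varepsilon_{i,s_i}}$. The relations \eqref{eq:wirt} imply that $\hat x_i=[\hat x_{p(i)},w_i]$. By induction on $i$, in the presence of \eqref{eq:wirt} the relations of $\cP$ are equivalent to the relations $x_i=\hat x_i$. Use these to eliminate $x_1,\dots,x_n$. We obtain a presentation of $G_\cP$, of length $O(4^{h(\cP)}|\cP|)$, with one relation for each generator other than $t_{0,1}$. That relation expresses the generator as a conjugate of a generator with smaller first index.

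Take an oriented unlink with one component for each $t_{i,k}$. Draw it so that a round circle $\eta_0$ encloses one strand of each of the components $t_{n,1},\dots,t_{n,s_n}$, and spells the word $\hat x_n$. For each relation, join the two components concerned by an oriented band whose core spells the conjugating word and avoids the disk bounded by $\eta_0$. The components and the bands form a tree, so the result is a ribbon knot $R$. Let $\eta_1,\dots,\eta_r$ be small round circles, one around each band. Then $\eta$ is an unlink, and the diagram has the required size.

The exterior $X$ of the ribbon disk has a $0$-handle, a $1$-handle for each component of the unlink, and a $2$-handle for each band. These handles give the presentation above. So $\pi_1(X)=G_\cP$, and $\eta_0$ represents $x_n$. Read from the boundary inwards, $X$ is obtained by attaching $2$-handles along $\eta_1,\dots,\eta_r$, followed by handles of higher index. Thus both conditions of Definition~\ref{def:marked} hold.
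\end{proof}

We can now complete the reduction.

\begin{proof}[Proof of Theorem~\ref{thm:word}]
Take the marked disk of Proposition~\ref{prop:kirby}. From its Kirby diagram we compute a triangulation of $M_R$ in polynomial time, so the number $N$ in Proposition~\ref{prop:criterion} is polynomial in $|\cP|$. By that proposition, $K=R(\eta;J)$ has properties (1) and (2).

It remains to draw a surgery diagram of $K$. Infection by $J$ along $\eta_i$ is the same as infection by a trefoil along each of $N$ parallel copies of $\eta_i$, pushed off with framing zero. Surgery on one component of the Whitehead link, with the appropriate coefficient $\pm1$, turns the other component into a trefoil and preserves its meridian and longitude. Hence infection by that trefoil along a curve is $\pm1$-surgery on the untwisted Whitehead double of the curve. So $K$ is represented by $C_0$ in the surgery diagram that consists of the $0$-framed curves $C_1,\dots,C_n,L_1,\dots,L_n$ and these $(2n+1)N$ Whitehead doubles. This diagram has polynomial size.

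For the last statement, apply Proposition~\ref{prop:criterion} to the marked disk of Proposition~\ref{prop:ribbon}. Now $N$ is polynomial in $|\cP|$ and $2^{h(\cP)}$. Tying $s$ parallel strands into $J$ with framing zero adds $O(Ns^2)$ crossings. So we obtain a planar diagram of the infected knot within the stated time.
\end{proof}

\end{document}
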